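\documentclass[a4paper, 11pt, reqno]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\preg}{\pi_1^{\rm reg}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\vol}{vol}
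\DeclareMathOperator{\Pic}{Pic}

\calclayout

\title[Fundamental groups, coregularity, and a uniform Jordan property]{Fundamental Groups, Coregularity, and a Uniform \\ Jordan Property for log Calabi-Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the orbifold fundamental group of a projective pair of log Calabi-Yau type up to an index that depends only on the dimension. If $(X,D)$ has dimension $n$ and absolute coregularity $c$, then $\preg(X,D)$ has a normal subgroup of index at most $J(n)$ which is a central extension of an abelian group with $2c$ generators by an abelian group with $n-c$ generators. The pair need not be klt, and both numbers are sharp.

The same description holds for finite groups acting on log Calabi-Yau pairs. In particular, klt Calabi-Yau pairs of fixed dimension satisfy a uniform Jordan property.
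\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about the extent to which the \emph{dimension} and the \emph{coregularity} of a complex projective pair determine its \emph{fundamental group}.

By a \emph{log Calabi-Yau structure} on $(X,D)$ we mean a generalized log canonical pair $(X,B,\bM)$ with $B\geq D$ and $K_X+B+\bM_X\sim_\QQ 0$. Its \emph{coregularity} is the dimension of a minimal log canonical center on a dlt model. The minimum over all such structures is the \emph{absolute coregularity} of $(X,D)$. We write $\preg(X,D)$ for the orbifold fundamental group of the smooth locus.

\subsection{Coregularity and fundamental groups}

Braun and Figueroa conjectured that for a klt pair of absolute coregularity $c$, the group $\preg(X,D)$ is virtually abelian of rank at most $2c$. They treated the cases $c\leq 3$ in~\cite{BF24}. After Fu, Guo, Song, and Wang had settled the case of klt varieties with $K_X\equiv 0$~\cite{FGSW26}, they proved the conjecture for all $c$~\cite{BF26}.

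This theorem has two limitations, and neither can be removed as long as one asks for an abelian subgroup~\cite{GLM23}. First, the index is not bounded in terms of $n=\dim X$. As a substitute, \cite[Conjecture~5.2]{BF24} predicts a solvable subgroup of bounded index and derived length at most $2n-1$, which~\cite{BF24,BF26} obtain for $c\leq 2$. Second, the theorem fails for log canonical pairs. For such pairs with $-(K_X+D)$ nef, Fu and Song proved virtual nilpotency, without bounds on index, rank, or class~\cite{FuS26}. Jiang and Li treat virtual two-step nilpotency for special quasi-projective manifolds, again without a uniform index~\cite{JL26}. Uniform results are available for surfaces~\cite{GLM23} and for pairs of Fano type~\cite{BFMS22,Mor21}.

Our main theorem deals with both limitations at once, in every dimension and every coregularity.

\begin{introthm}\label{thm-main}
For every $n$ there is a constant $J(n)$ with the following property. Let $X$ be a normal projective variety of dimension $n$ and $D$ an effective $\QQ$-divisor. Assume that $(X,D)$ has a log Calabi-Yau structure of coregularity $c$; for instance, $c$ may be the absolute coregularity. Then $\preg(X,D)$ has a normal subgroup $N$ of index at most $J(n)$ which is a central extension
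$$1\longrightarrow T\longrightarrow N\longrightarrow Q\longrightarrow 1,$$
where $T$ and $Q$ are abelian groups generated by at most $n-c$ and $2c$ elements, respectively. If $(X,D)$ is klt, then $T$ is finite.
\end{introthm}

The elements of $T$ are products of loops around the $n-c$ boundary divisors through one minimal log canonical center. When $T$ is finite, $N$ is virtually abelian of rank at most $2c$, so Theorem~\ref{thm-main} contains the theorem of Braun and Figueroa. It also proves~\cite[Conjecture~5.2]{BF24} in a stronger form, and it supplies the bounds on index and rank asked for in~\cite[Conjecture~2]{GLM23}:

\begin{introcor}\label{cor-nilp}
In the situation of Theorem~\ref{thm-main}, the group $\preg(X,D)$ has a normal subgroup of index at most $J(n)$ which is nilpotent of class at most two and generated by at most $n+c$ elements. This subgroup is abelian if $c=0$ or $c=n$.
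\end{introcor}

\begin{introcor}\label{cor-nef}
Let $(X,D)$ be a projective log canonical pair of dimension $n$ with $-(K_X+D)$ nef. Then $\preg(X,D)$ has a normal subgroup of index at most $J(n)$ which is nilpotent of class at most two and generated by at most $2n$ elements. If $(X,D)$ is klt, this subgroup can be chosen abelian.
\end{introcor}

Section~\ref{sec-sharp} shows that the numbers $n-c$ and $2c$ are sharp for all $0\leq c\leq n$, and that class two is unavoidable for all $0<c<n$, already for klt pairs. The constant $J(n)$ is not explicit.

\subsection{Finite groups acting on log Calabi-Yau pairs}

We obtain Theorem~\ref{thm-main} by studying all finite quotients of the fundamental group. Most of the work therefore goes into the following statement.

\begin{introthm}\label{thm-finite}
Let $G$ be a finite group acting faithfully on a normal projective variety of dimension $n$ and preserving a log Calabi-Yau structure of coregularity $c$. Then $G$ has a normal subgroup of index at most $J(n)$ which is a central extension of an abelian group with at most $2c$ generators by an abelian group with at most $n-c$ generators.

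In particular, if the structure is generalized klt, then $G$ has a normal abelian subgroup of index at most $J(n)$ with at most $2n$ generators.
\end{introthm}

For rationally connected varieties, the uniform Jordan property is due to Prokhorov and Shramov~\cite{PS16}, using Birkar's boundedness theorem~\cite{Bir21}. For an arbitrary variety, Guld found subgroups of class at most two whose index is bounded in terms of the variety~\cite{Gul20}.

The proof has three parts. Sections~\ref{sec-kappa} and~\ref{sec-CY} treat varieties with $K_X\equiv 0$. There we show that a large abelian group $A$ acting on a variety $F$ of Kodaira dimension zero forces a fibration on $F\times F$. We use the differentiation method of~\cite{EKL95}, and the principle of~\cite{HK03} that small Seshadri constants produce fibrations. To our knowledge, the idea of testing local positivity on $(F\times F)/A$ against a determinant that vanishes along the diagonal comes from the recent work on the index conjecture, see~\cite{OAI26}; we use no result from there. Section~\ref{sec-klt} passes to generalized klt pairs, and borrows from~\cite{Gul20} the use of characters to obtain centrality. Section~\ref{sec-covers} finds a minimal log canonical center with bounded orbit. This is an equivariant counterpart of Birkar's bound on Stein degrees~\cite{Bir22} (see also~\cite{BQ26}), and it is close to Moraga's results in the Fano type case~\cite{Mor21}.

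Apart from published results, the proofs rely on three recent preprints: \cite{FGSW26}, \cite{FuS26}, and the torsion theorem of Looper and Yap~\cite{LY26}. What we need from them is stated in Theorems~\ref{thm-inputs} and~\ref{thm-LY}.

\section{Preliminaries}

In this section, we fix conventions and collect the known results that are used repeatedly. Varieties are complex and projective, varieties carrying a pair are normal, and divisors and b-divisors have rational coefficients. A number is \emph{bounded} if it is at most a constant that depends only on the dimension of the variety under consideration. We abbreviate ${\rm pr}_1^*L+{\rm pr}_2^*L'$ by $L\boxplus L'$.

\subsection{The Jordan property}

\begin{definition}
A finite group is \emph{$r$-Jordan} if it has an abelian subgroup of bounded index that is generated by at most $r$ elements.
\end{definition}

\begin{lemma}\label{lem-groups}
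Let $r$ and $s$ be bounded, and let $K$ be a normal subgroup of a finite group $G$.
\begin{enumerate}
\item Subgroups and quotients of $r$-Jordan groups are $r$-Jordan. The product of an $r$-Jordan and an $s$-Jordan group is $(r+s)$-Jordan.
\item An $r$-Jordan group has a characteristic abelian subgroup of bounded index.
\item If $|K|$ is bounded and $G/K$ is $r$-Jordan, then $G$ is $r$-Jordan.
\item If $G$ has an abelian subgroup of bounded index, $K$ is $r$-Jordan, and $G/K$ is $s$-Jordan, then $G$ is $(r+s)$-Jordan.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. For (2), let $A$ be an abelian subgroup of index $j$ with $r$ generators. The subgroup generated by all $j!$-th powers lies in $A$ and has index at most $j(j!)^r$.

For (3), we pass to a subgroup of bounded index so that $K$ is central and $G/K$ is abelian with $r$ generators. The $|K|$-th powers of lifts of these generators are central, and they generate a subgroup of index at most $|K|^{r+1}$. For (4), we may assume that $G$ is abelian. We then take the $r$ generators in $K$ together with lifts of the $s$ generators in $G/K$.
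\end{proof}

\begin{theorem}[\cite{MT15}]\label{thm-MT}
Let $\mathcal C$ be a set of finite groups that is closed under taking subgroups. Assume that every group in $\mathcal C$ whose order has at most two prime divisors has an abelian subgroup with $r$ generators and index at most $j$. Then there is a constant $j'$ such that every group in $\mathcal C$ has an abelian subgroup with $r$ generators and index at most $j'$.
\end{theorem}

\begin{theorem}[\cite{Bir21,PS16}]\label{thm-BAB}\
\begin{enumerate}
\item For a Fano variety $F$ with canonical singularities, there is a bounded $m$ such that $-mK_F$ is very ample, of bounded degree, and with bounded $h^0$.
\item A finite group acting faithfully on a rationally connected variety of dimension $n$ is $n$-Jordan.
\end{enumerate}
\end{theorem}

In (2), a subgroup of bounded index has a fixed point on an equivariant resolution by~\cite[Theorem~4.2]{PS16}. It thus embeds into ${\rm GL}_n(\CC)$, which accounts for the number of generators.

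\subsection{Generalized pairs and coregularity}

We use generalized pairs as in~\cite{FS23,BF24}, and we omit the word `generalized' in front of lc, klt, and dlt. Given a log Calabi-Yau structure $(X,B,\bM)$, we write $a(E)$ for the log discrepancy of a prime divisor $E$ over $X$. A finite group $G$ acting on $X$, not necessarily faithfully, \emph{preserves} the structure if $a(gE)=a(E)$ for all $g$ and $E$. The translates of $\bM$ are then $\QQ$-linearly equivalent, and we replace $\bM$ by their average. We need the following standard facts.

\begin{enumerate}
\item[(P1)] $\QQ$-factorial dlt modifications exist. On such a model, the lc centers are the strata of $\lfloor B\rfloor$. They are normal, and adjunction gives each of them a dlt log Calabi-Yau structure whose lc centers are the smaller strata it contains. The minimal ones are klt and all have the same dimension, which is the coregularity~\cite{FS23}. If the structure is klt, we regard $X$ as the minimal lc center.
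\item[(P2)] Pushing forward by a birational contraction gives a log Calabi-Yau structure with the same log discrepancies. If $G$ preserves the structure, then $X/G$ carries a structure with log discrepancies $a(E)/r_E$, where $r_E$ is the ramification index. It has the same coregularity~\cite{FMP22}.
\item[(P3)] Let $f\colon X\to W$ be a contraction and $(X,B,\bM)$ an lc pair with $K_X+B+\bM_X\sim_\QQ f^*R$. The canonical bundle formula~\cite[Theorem~1.4, Proposition~4.16]{Fil20} gives an lc pair $(W,B_W,\bN)$ with $K_W+B_W+\bN_W\sim_\QQ R$. The log discrepancy of a divisor over $W$ is the lc threshold of its pullback over its generic point. The lc centers of $W$ are the images of those lc centers of $X$ that do not dominate $W$. In particular, the construction is equivariant and preserves the klt property.
\end{enumerate}

We use the results of~\cite{BCHM10} in their equivariant form, see~\cite{Pro21}.

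\begin{lemma}\label{lem-models}
Let a finite group $G$ preserve a log Calabi-Yau structure on $Y$. There is an equivariant birational morphism $Y'\to Y$ such that $Y'$ is $G\QQ$-factorial with canonical singularities, the crepant boundary $B'$ is effective, and every exceptional divisor is a component of $B'$. Moreover:
\begin{enumerate}
\item If $Y$ is not uniruled, then $K_{Y'}\equiv 0$ and the structure is klt.
\item If $Y\to W_0$ is an equivariant contraction with uniruled general fiber, then there is an equivariant birational contraction $Y'\dashrightarrow Y''$ over $W_0$ and a $G$-Mori fiber space $Y''\to W$ over $W_0$, with $Y''$ canonical and $G\QQ$-factorial.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_1$ be a $\QQ$-factorial dlt modification of $Y/G$, and let $Y_1$ be its normalization in $\CC(Y)$. The orbifold branch divisor on $X_1$ is at most the boundary and has coefficients less than one. Hence $Y_1$ is klt and $G\QQ$-factorial. Let $Y'\to Y_1$ extract exactly the divisors with log discrepancy less than one with respect to $(Y_1,0)$. They satisfy $a(E)<1$, and $Y'$ is canonical.

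If $Y$ is not uniruled, then $K_{Y'}$ is pseudo-effective~\cite{BDPP13}. This forces $B'=0$ and $K_{Y'}\equiv 0$, so the dlt structure on $X_1$ has no lc place. For (2), run an equivariant $K_{Y'}$-MMP over $W_0$.
\end{proof}

\subsection{Orbifold fundamental groups}

Let $D_{\rm st}=\sum(1-1/m_i)D_i$, with $m_i\in\ZZ_{\geq 2}\cup\{\infty\}$, be the largest divisor of this form that is at most $D$. The group $\preg(X,D)$ is obtained from $\pi_1(X_{\rm reg}\setminus\Supp D_{\rm st})$ by killing the $m_i$-th power of a loop around $D_i$ whenever $m_i<\infty$. It is finitely generated. A birational contraction $\phi\colon X\dashrightarrow X'$ induces a surjection $\preg(X',\phi_*D)\twoheadrightarrow\preg(X,D)$, because $\phi^{-1}$ is an open immersion outside codimension two.

\begin{theorem}\label{thm-inputs}\
\begin{enumerate}
\item {\rm (\cite[Theorem~1]{Bra21}, see also~\cite{BFMS22}.)} If $(X,D)$ is klt, then every point has an analytic neighborhood $U$ with $\preg(U,D|_U)$ finite.
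\item {\rm (\cite[Theorem~1.3]{FGSW26}.)} If $X$ is klt, $K_X\equiv0$, and every finite quasi-\'etale cover of $X$ has irregularity zero, then $\pi_1(X_{\rm reg})$ is finite.
\item {\rm (\cite[Theorem~1.3]{FuS26}.)} If $(X,D)$ is lc and $-(K_X+D)$ is nef, then $\preg(X,D)$ is virtually nilpotent.
\end{enumerate}
\end{theorem}

\section{Abelian Actions in Kodaira Dimension Zero}\label{sec-kappa}

In this section, we construct a fibration from a large abelian group of automorphisms.

A \emph{thin fibration} is a dominant rational map whose base has positive dimension, and whose very general fiber is irreducible, of positive dimension, and not birational to a smooth variety of general type. A \emph{semilinear automorphism} of a variety is an automorphism of the underlying scheme, which may act nontrivially on $\CC$. We keep track of these because the results will be applied to a geometric generic fiber.

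\begin{lemma}\label{lem-gap}
For every $n$ there is a constant $\theta=\theta(n)\in(0,1)$ with the following property. Let $(X,\Delta)$ be a klt pair of dimension $n$ with $P\sim_\QQ K_X+\Delta$ ample. Let $A$ be a finite group that acts faithfully on $X$ and preserves the $\QQ$-linear class of $P$. Let $\cP$ be the set of $A$-invariant effective $\QQ$-divisors in this class, and let $\mu$ be the supremum of their multiplicities at a very general point. If
$$(P^n/|A|)^{1/n}<\theta\min\{1,\mu\},$$
then $X$ has a thin fibration that is preserved by every semilinear automorphism normalizing $A$ and fixing the class of $P$.
\end{lemma}

\begin{proof}
By~\cite[Theorem~1.4]{HMX13}, there is an $m=m(n)$ with the following property: for a finite group acting on a smooth variety of general type of dimension less than $n$, the invariant $m$-canonical forms define a birational map of the quotient. Put $\Lambda=2mn+1$ and $\theta=\min\{1/(8m),1/(2\Lambda^{n-1})\}$.

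Write $P$ as the pullback of an ample $\QQ$-divisor $\bar P$ on $\bar X=X/A$. For divisible $k$, put $V_k=H^0(\bar X,k\bar P)\subset H^0(X,kP)$. The elements of $\cP$ are the divisors $\frac1k{\rm div}(\sigma)$ with $0\neq\sigma\in V_k$.

Choose a countable algebraically closed field $k_0\subset\CC$ over which these data are defined. Call a point \emph{generic} if it lies on no proper subvariety defined over $k_0$. Any two generic points are conjugate under $\Aut(\CC/k_0)$. Hence the Seshadri constant $\epsilon$ of $\bar P$ is the same at the images of all generic points. Since $0<\epsilon\leq(\bar P^n)^{1/n}$, we have
\begin{equation}\label{eq-eps}
8m\epsilon<1\qquad\text{and}\qquad 2\epsilon\Lambda^{n-1}<\mu.
\end{equation}
For a generic point $x$ and $0<t<\mu$, let $\Bs_t(x)$ be the intersection of the supports of all $D\in\cP$ with $\mult_xD>t$. These proper closed subsets increase with $t$. There is a curve $\bar C\subset\bar X$ through the image $\bar x$ of $x$ with
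\begin{equation}\label{eq-curve}
\bar P\cdot\bar C<2\epsilon\mult_{\bar x}\bar C.
\end{equation}
For $t\geq2\epsilon$, the preimage of any such curve lies in $\Bs_t(x)$.

\medskip\noindent
\textit{Step 1:} We show that every component $Z$ of $\Bs_t(x)$ through $x$ satisfies
\begin{equation}\label{eq-diff}
\mult_ZD\geq\mult_xD-t\qquad\text{for all }D\in\cP.
\end{equation}

The variety $Z$ is defined over a finite extension of $k_0(x)$. So there are an \'etale morphism $U\to X$, $u\mapsto x_u$, a generic point $u_0\in U$ over $x$, and a subvariety $\mathcal Z\subset U\times X$ with fiber $Z$ over $u_0$. For generic $u$, the fiber $Z_u$ is a component of $\Bs_t(x_u)$ through $x_u$. In particular, $\mathcal Z$ dominates $X$.

Let $\sigma\in V_k$ have order $j$ at $x$. The sections of order at least $j$ at $x_u$ form a vector bundle near $u_0$, so $\sigma$ extends to a family $\sigma_u$ of such sections. If $|\alpha|<j-kt$, then $\partial_u^\alpha\sigma_u\in V_k$ has order greater than $kt$ at $x_u$, so it vanishes on $\mathcal Z$. Since $\mathcal Z$ dominates $X$, derivatives in the direction of $U$ suffice to compute the multiplicity along $\mathcal Z$, see~\cite[Section~2]{EKL95}. Thus the family has multiplicity at least $j-kt$ along $\mathcal Z$. Restricting to $u_0$ gives~\eqref{eq-diff}.

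\medskip\noindent
\textit{Step 2:} We construct the fibration.

For the $n$ values $t=2\epsilon\Lambda^i$ with $0\leq i\leq n-1$, the local dimension $\dim_x\Bs_t(x)$ lies between $1$ and $n-1$. Hence we can fix $t\geq2\epsilon$ with $\Lambda t<\mu$ and $\dim_x\Bs_t(x)=\dim_x\Bs_{\Lambda t}(x)$. Let $Z$ be a component of $\Bs_t(x)$ through $x$ of this dimension. It is also a component of $\Bs_{\Lambda t}(x)$.

A very general $y\in Z$ is generic in $X$ and lies on no other component of $\Bs_{\Lambda t}(x)$. By~\eqref{eq-diff}, $\mult_xD>\Lambda t$ implies $\mult_yD>t$. So $\Bs_t(y)\subset\Bs_{\Lambda t}(x)$, and comparing dimensions shows that $\Bs_t(y)$ equals $Z$ near $y$.

By conjugation, for every generic $x$ the set $\Bs_t(x)$ has a unique component $Z_x$ through $x$, and $Z_y=Z_x$ for very general $y\in Z_x$. Thus $Z_x$ is defined over $k_0(x)$, and $x\mapsto Z_x$ is a rational map to the Chow variety whose very general fibers are the $Z_x$. A semilinear automorphism as in the statement permutes $\cP$, so it permutes these fibers.

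\medskip\noindent
\textit{Step 3:} We show that $Z=Z_x$ is not of general type.

For some $k$, the set $\Bs_{\Lambda t}(x)$ is the base locus of a linear system in $V_k$ whose members have order greater than $k\Lambda t$ at $x$. By~\eqref{eq-diff}, they have order at least $k(\Lambda-1)t$ along $Z$. A suitable multiple of a sum of general members is thus a divisor $D\sim_\QQ\gamma P$ with
$$\gamma\leq\frac{n}{(\Lambda-1)t}\leq\frac1{4m\epsilon},$$
such that $(X,\Delta+D)$ is lc at the generic point of $Z$ and has $Z$ as a component of its non-klt locus. Tie breaking and Kawamata's subadjunction~\cite[\S\S8.6--8.7]{Kol07}, with one more copy of $P$ for the perturbations, give
$$(2+\gamma)P|_{Z^\nu}\sim_\QQ K_{Z^\nu}+\Xi,\qquad\Xi\geq0,$$
on the normalization $Z^\nu$. After averaging, $\Xi$ is invariant under the stabilizer $A_Z$ of $Z$. The quotient $Z^\nu/A_Z$ is the normalization of the image $\bar Z\subset\bar X$.

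Suppose that $Z$ is of general type. Take a very general $y\in Z$ and a curve $\bar C$ satisfying~\eqref{eq-curve} at $\bar y$. By Step~2, $\bar C\subset\bar Z$. The $A_Z$-invariant $m$-canonical forms on an equivariant resolution of $Z$ embed a neighborhood of $\bar y$ in $\bar Z$. So one of them, say $\omega$, vanishes at $\bar y$ but not along $\bar C$. The divisor $\frac1m{\rm div}(\omega)+\Xi$ descends to an effective divisor on $Z^\nu/A_Z$ in the class of $(2+\gamma)\bar P$. It does not contain the strict transform of $\bar C$. Therefore
$$\tfrac1m\mult_{\bar y}\bar C\leq(2+\gamma)\bar P\cdot\bar C<2\epsilon(2+\gamma)\mult_{\bar y}\bar C.$$
This gives $1<4m\epsilon+\frac12$, contradicting~\eqref{eq-eps}.
\end{proof}

We also need the following consequence of a theorem of Campana and P\u{a}un.

\begin{lemma}\label{lem-CP}
Let $F$ be smooth of dimension $d$ with $K_F$ pseudo-effective. If there is a nonzero map $\OO_F(R)\to\Omega_F^{\otimes e}$, then $eK_F-R$ is pseudo-effective.
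\end{lemma}

\begin{proof}
The wedge product turns the given map into a nonzero map $(\Omega_F^{d-1})^{\otimes e}\to\OO_F(eK_F-R)$. Its image is a torsion-free quotient of a tensor power of $\Omega_F$. Such quotients have pseudo-effective determinant by~\cite{CP19}.
\end{proof}

\begin{proposition}\label{prop-thin}
For every $d$ there is a constant $C(d)$ with the following property. Let $F$ be a smooth variety of dimension $d\geq1$ with $\kappa(F)=0$. Let $A$ be a finite abelian group acting faithfully on $F$, and let $H$ be an invariant ample divisor. If $|A|>C(d)$, then $F\times F$ has a thin fibration that is preserved by the exchange of the factors, and by the diagonal action of every semilinear automorphism of $F$ normalizing $A$ and fixing the class of $H$.
\end{proposition}

\begin{proof}
We assume that there is no such fibration, and we bound $|A|$. Let $\theta=\theta(2d)$. Since $K_F$ is not big, there is a rational $\delta>0$ such that the volume $v>0$ of $L=K_F+\delta H$ satisfies $2v^{1/d}<\theta$. By~\cite{BCHM10}, $L$ has an ample model $F\dashrightarrow F^c$. This map is a birational contraction, and on $F^c$ the class of $L$ is that of a klt log canonical divisor. All automorphisms in the statement act on $F^c$.

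We apply Lemma~\ref{lem-gap} to $F^c\times F^c$, with $P=L\boxplus L$ and the diagonal action of $A$. The number $\mu$ can equally be computed on $F\times F$. Since $\vol(P)=\binom{2d}{d}v^2\leq4^dv^2$, we get
\begin{equation}\label{eq-upper}
\mu\leq2\theta^{-1}v^{1/d}|A|^{-1/(2d)}<1.
\end{equation}
Put $\lambda=\frac15(v/(3\cdot d!))^{1/d}<1$. We will prove that
\begin{equation}\label{eq-lower}
\lambda\leq2(d+2)\mu.
\end{equation}
Combining~\eqref{eq-upper} and~\eqref{eq-lower}, the factor $v^{1/d}$ cancels and $|A|$ is bounded. To prove~\eqref{eq-lower}, we may assume $\lambda>2d\mu$. Below, $k$ is sufficiently large and divisible.

\medskip\noindent
\textit{Step 1:} Let $\rho_i$ be the rank of $S^i\Omega_F$. We show that
\begin{equation}\label{eq-count}
\dim H^0(F,S^i\Omega_F(2kL))^A\leq\rho_i(5k)^dv/|A|\qquad\text{for }0\leq i\leq k.
\end{equation}

Every character of $A$ occurs in $H^0(F,kL)$. Multiplying by one eigenvector for each character, we see that it suffices to show $h^0(F,S^i\Omega_F(3kL))\leq\rho_i(5k)^dv$. We regard these sections as sections on the smooth locus of $F^c$.

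Fix a large divisible $\ell$ and a general complete intersection $C\subset F^c$ of $d-1$ members of $|\ell L|$. As $F^c$ is not uniruled, $\Omega_{F^c}|_C$ is nef~\cite{Miy87}. Its degree is at most $L\cdot C=\ell^{d-1}v$. Hence all subbundles of
$$\mathcal E_a=S^i\Omega_{F^c}((3k-a\ell)L)|_C$$
have slope at most $(4k-a\ell)\ell^{d-1}v$. It follows that $h^0(\mathcal E_a)=0$ for $a>4k/\ell$, and that $h^0(\mathcal E_a)\leq\rho_i(4k\ell^{d-1}v+1)$ for all $a\geq0$.

We filter our sections by their order $a$ along $C$. The $a$-th graded piece embeds into a sum of copies of $H^0(\mathcal E_a)$, one for each monomial of degree $a$ in $d-1$ variables. So the total dimension is at most
$$\rho_i(4k/\ell+1)^{d-1}(4k\ell^{d-1}v+1)\leq\rho_i(5k)^dv.$$

\medskip\noindent
\textit{Step 2:} We find many invariant sections that vanish to high order along the graphs of the elements of $A$.

The space $V=H^0(F\times F,kP)^A$ has dimension
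$$r=(1+o(1))\frac{k^{2d}v^2}{(d!)^2|A|}.$$
If $\sigma\in V$ has order $i$ along the diagonal, its leading term is an invariant section of $S^i\Omega_F(2kL)$. By~\eqref{eq-count}, the sections of order at least $k\lambda$ along the diagonal have codimension at most
$$\sum_{i<k\lambda}\rho_i\frac{(5k)^dv}{|A|}=(1+o(1))\frac{(k\lambda)^d}{d!}\cdot\frac{(5k)^dv}{|A|}=\left(\tfrac13+o(1)\right)r.$$
Since $A$ is abelian, its action on the first factor alone preserves $V$. Therefore, for each $g\in A$ and $y\in F$, there is a basis of $V$ whose orders at $(gy,y)$ add up to at least $rk\lambda/2$.

\medskip\noindent
\textit{Step 3:} We form the Wronskian of $V$.

Over a dense open set, the filtration by order of vanishing at a point is a filtration of $V\otimes\OO_{F\times F}$ by subbundles. Its $j$-th graded piece, of rank $r_j$ say, embeds into $S^j\Omega_{F\times F}(kP)$. We have $e:=\sum jr_j\leq rk\mu$ by the definition of $\mu$. Taking determinants, we get a nonzero section $w$ of
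$$\OO(rkP)\otimes\bigotimes_j\bigwedge^{r_j}S^j\Omega_{F\times F}\ \subset\ \Omega_{F\times F}^{\otimes e}(rkP)$$
over this open set.

Choose local coordinates and a local trivialization of $kP$. The components of $w$ are then the determinants $\det(\partial^{\alpha_i}\sigma_l/\alpha_i!)_{i,l}$, where $\sigma_1,\dots,\sigma_r$ is a basis of $V$ and exactly $r_j$ of the multi-indices $\alpha_i$ have length $j$. Indeed, these matrices are block triangular in a basis adapted to the filtration at a given point. Hence $w$ extends to all of $F\times F$. A change of basis only multiplies $w$ by a constant. So by Step~2, the order of $w$ at every point $(gy,y)$ is at least $rk\lambda/2-e\geq rk(\lambda/2-\mu)$.

\medskip\noindent
\textit{Step 4:} We deduce~\eqref{eq-lower}.

Let $(y',y)$ be a very general point and restrict $w$ to $F\times\{y\}$. There, $\Omega_{F\times F}$ becomes $\Omega_F\oplus\OO_F^{\oplus d}$. So for some $e'\leq rk\mu$, we get a nonzero section of $\Omega_F^{\otimes e'}(rkL)$ of order at least $rk(\lambda/2-\mu)$ at every point of the orbit $Ay$.

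Let $\pi\colon\tilde F\to F$ be the blow-up of this orbit, with exceptional divisor $E$. We pull the section back and apply Lemma~\ref{lem-CP} on $\tilde F$. As $K_{\tilde F}=\pi^*K_F+(d-1)E$ is pseudo-effective, so is
$$\mu K_{\tilde F}+\pi^*L-(\lambda/2-\mu)E=\pi^*(L+\mu K_F)-(\lambda/2-d\mu)E.$$
The divisor $L-\mu K_F$ is big, since $\mu<1$. Hence $2\pi^*L-(\lambda/2-d\mu)E$ is big. So there is an effective $D\sim_\QQ L$ with multiplicity at least $(\lambda/2-d\mu)/2$ at all points of $Ay$. After averaging, $D$ is invariant. Evaluating $D\boxplus D$ at $(y',y)$ gives $\lambda/2-d\mu\leq2\mu$, which is~\eqref{eq-lower}.
\end{proof}

\section{Finite Groups Acting on Calabi-Yau Varieties}\label{sec-CY}

In this section, we prove the uniform Jordan property for canonical varieties with numerically trivial canonical class. Fibrations in abelian varieties are handled by the following case of the geometric torsion theorem.

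\begin{theorem}[{\cite[Theorem~10.7]{LY26}}]\label{thm-LY}
Let $\mathcal A$ be an abelian variety over $\CC(t)$ with trivial $\CC(t)/\CC$-trace. Then the order of a torsion point of $\mathcal A(\CC(t))$ is bounded in terms of $\dim\mathcal A$.
\end{theorem}

We first consider the irreducible factors of the Beauville-Bogomolov decomposition.

\begin{lemma}\label{lem-irreducible}
Let $Y$ be a canonical variety of dimension $n\geq2$ with $K_Y\sim0$, $q(Y)=0$, and stable tangent sheaf. Every finite group $G\leq\Aut(Y)$ has a normal subgroup $K$ such that
\begin{enumerate}
\item $G/K$ is $n$-Jordan, and
\item every abelian subgroup of $K$ that is normal in $G$ has bounded order.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the $G$-invariant subfields $\CC\subseteq k\subsetneq\CC(Y)$ that are algebraically closed in $\CC(Y)$, and over which the geometric generic fiber is not of general type. The field $\CC$ is one of them. Choose $k$ of maximal transcendence degree. Represent the inclusion by an equivariant morphism $Y'\to W$ of smooth projective models, and let $K$ be the kernel of the action on $W$.

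The variety $W$ is rationally connected. Otherwise, by~\cite{GHS03,BDPP13}, $Y$ would dominate a smooth variety $W'$ with $0<\dim W'<n$ and $K_{W'}$ pseudo-effective. The pullback of $\Omega_{W'}$ would then contradict stability. Now (1) follows from Theorem~\ref{thm-BAB}.

Let $F$ be the geometric generic fiber of $Y'\to W$. We regard it as a complex variety through an isomorphism $\bar k\simeq\CC$. Let $\cG$ be the group of pairs $(g,\tau)$, where $g\in G$ and $\tau\in\Aut(\bar k)$ extends the action of $g$ on $k$. It acts on $F$ by semilinear automorphisms. A $\cG$-invariant subfield of $\bar k(F)$ containing $\bar k$ descends to a $G$-invariant subfield of $\CC(Y)$. So by the maximality of $k$, \emph{the variety $F$ has no $\cG$-invariant thin fibration}. Note that $K_F$ is effective, because $K_{Y'}$ is.

We claim:
\begin{equation}\label{eq-big}
\text{if $R$ has $\cG$-invariant linear class and $\kappa(F,R)>0$, then $K_F+R$ is big.}
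\end{equation}
Otherwise, resolve the Iitaka fibration of $K_F+R$ by $\pi\colon F'\to F$. It is also the Iitaka fibration of $K_{F'}+\pi^*R$. This divisor thus has Iitaka dimension zero on a very general fiber, so the fiber is not of general type. We would get an invariant thin fibration, which proves the claim. Since $F$ is not of general type, \eqref{eq-big} gives $\kappa(F)=0$.

\medskip\noindent
\textit{Case 1:} We assume that $q(F)>0$, and we bound $|K|$.

The Albanese map of $F$ is surjective with connected fibers~\cite{Kaw81}. If the general fiber had positive dimension, it could not be of general type, by the subadditivity theorem of~\cite{Kol87}. So the map is birational. Hence $K$ acts faithfully on a torsor under an abelian variety $\mathcal A$ over $k$. By Minkowski's bound, a subgroup $K_0\leq K$ of bounded index acts by translations, so that $K_0\leq\mathcal A(k)$.

Spread $\mathcal A$ and $K_0$ out over an open set $U\subset W$ over which $Y'$ is smooth. Since $H^1(Y',\QQ)=0$, the global invariant cycle theorem~\cite{Del71} shows that the monodromy on the first cohomology of the fibers has no invariants. As $W$ is rationally connected, by~\cite{Kol00} there is a morphism from an open subset of $\mathbb A^1$ to $U$ that is surjective on \'etale fundamental groups. The pullback of $\mathcal A$ still has no invariants in its first $\ell$-adic cohomology, so it has trivial trace. Distinct torsion sections remain distinct on it. By Theorem~\ref{thm-LY}, $|K_0|$ is bounded.

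\medskip\noindent
\textit{Case 2:} We assume that $q(F)=0$.

Let $A\leq K$ be abelian and normal in $G$, and suppose that $|A|>C(\dim F)$. We apply Proposition~\ref{prop-thin} with the restriction of a $G$-invariant ample divisor on $Y'$. It yields a thin fibration $\phi\colon F\times F\dashrightarrow S$ that is invariant under $\cG$ and the exchange of the factors.

Take a nonconstant function $u\in\bar k(S)$. Its orbit under these automorphisms is finite. Let $R'$ be the sum of the polar divisors on $F\times F$ of the functions in this orbit. It is invariant, it has positive Iitaka dimension, and none of its components dominates $S$. Since $q(F)=0$, we have $\Pic(F\times F)=\Pic(F)\oplus\Pic(F)$. So $R'\sim R\boxplus R$ for a divisor $R$ as in~\eqref{eq-big}. Hence $K_{F\times F}+R'$ is big.

Resolve $\phi$ by $\pi\colon M\to F\times F$. Every exceptional divisor has positive discrepancy, and $K_{F\times F}$ is effective. So for $j\gg0$, the class
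$$jK_M+\pi_*^{-1}R'-\pi^*(K_{F\times F}+R')$$
is effective. It follows that $K_M$ is big on a general fiber of $M\to S$. This contradicts the thinness of $\phi$.
\end{proof}

\begin{proposition}\label{prop-irreducible}
In the situation of Lemma~\ref{lem-irreducible}, the group $G$ is $n$-Jordan.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm-MT} and Burnside's theorem, we may assume that $G$ is solvable. By Lemma~\ref{lem-groups}(3), it suffices to bound $|K|$.

First let $G$ be nilpotent. Choose $A\leq K$ maximal among the abelian subgroups that are normal in $G$. Then $C_K(A)=A$, for otherwise $C_K(A)/A$ would meet the center of $G/A$ and we could enlarge $A$. So $K/A$ embeds into $\Aut(A)$, and $|K|$ is bounded.

Now let $G$ be solvable, and let $\Phi$ be the Fitting subgroup of $K$. By the nilpotent case and Lemma~\ref{lem-groups}(2), $\Phi$ has a characteristic abelian subgroup of bounded index. This subgroup is normal in $G$, so $|\Phi|$ is bounded. Since $C_K(\Phi)\leq\Phi$, the order of $K$ is bounded as well.
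\end{proof}

For a divisorial sheaf $\cN$ on $Z$, we write $\Aut(Z,\cN)$ for the group of automorphisms of $Z$ together with a lift to $\cN$.

\begin{theorem}\label{thm-CY}
Let $Z$ be a canonical variety of dimension $n$ with $K_Z\equiv0$, and let $\cN$ be a numerically trivial $\QQ$-Cartier divisorial sheaf. Finite subgroups of $\Aut(Z)$ are $2n$-Jordan, and finite subgroups of $\Aut(Z,\cN)$ are $(2n+1)$-Jordan.
\end{theorem}

\begin{proof}
By~\cite[Theorem~1.5]{HP19}, $Z$ has a quasi-\'etale cover $A\times Y$, where $A$ is an abelian variety and $Y=\prod Y_i$ is a product of irreducible Calabi-Yau and symplectic varieties. All quasi-\'etale covers of the $Y_i$ satisfy the hypotheses of Lemma~\ref{lem-irreducible}, see~\cite[Section~8]{GKP16}. By Theorem~\ref{thm-inputs}(2), we may assume that $Y_{\rm reg}$ is simply connected. After an isogeny of $A$, the cover corresponds to a characteristic subgroup of $\pi_1(Z_{\rm reg})$. Then our finite group $G$ is a quotient of the finite group of its lifts, so we may assume that $Z=A\times Y$.

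We have ${\rm Cl}(Z)=\Pic(A)\oplus{\rm Cl}(Y)$. A numerically trivial class on $Y$ is torsion, hence zero. So $\cN$ is the pullback of some $\cN_A\in\Pic^0(A)$.

The $Y_i$ have no reflexive one-forms and no vector fields, and their tangent sheaves are simple. So there are no nonzero maps between the summands of $T_Z$ coming from different factors, and $G$ permutes these summands. A subgroup of bounded index therefore lies in $\Aut(A,\cN_A)\times\prod\Aut(Y_i)$. By Minkowski's bound, we may assume that it acts on $A$ by translations. Since $\cN_A\in\Pic^0(A)$, the lifts of translations form a commutative extension of $A$ by $\CC^*$. Both claims now follow from Proposition~\ref{prop-irreducible} and Lemma~\ref{lem-groups}(1).
\end{proof}

\section{Finite Groups Acting on klt Calabi-Yau Pairs}\label{sec-klt}

In this section, we prove the klt case of Theorem~\ref{thm-finite}. The induction runs along Mori fiber spaces, and the action on the fibers is recorded by linearized sheaves on the base. Arbitrary sheaves would give rise to Heisenberg groups, so we single out a suitable class.

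\begin{definition}
Let $(S,B,\bM)$ be a klt log Calabi-Yau structure. A $\QQ$-divisor $R$ on $S$, or a divisorial sheaf $\OO_S(R)$, is \emph{moderate} if for some $a>0$ and both signs we can write
$$-aK_S\pm R\sim_\QQ E^\pm+\bN^\pm_S,$$
with $E^\pm$ effective and $\bN^\pm$ a nef b-divisor.
\end{definition}

Since $-K_S\sim_\QQ B+\bM_S$, the moderate divisors form a $\QQ$-vector space that contains $K_S$ and every component of $B$. Pushing forward by a birational contraction preserves moderateness. So does taking the reflexive pullback to the model of Lemma~\ref{lem-models}, because all its exceptional divisors are boundary components.

\begin{lemma}\label{lem-descent}
Let a finite group $G$ preserve a klt log Calabi-Yau structure on $S$, and let $\cN$ be a moderate $G$-linearized divisorial sheaf. Let $S\to W_0$ be an equivariant contraction with uniruled general fiber. Then there exist
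\begin{enumerate}
\item a $G$-variety $W$ with $\dim W<\dim S$, an invariant klt log Calabi-Yau structure, and an equivariant surjection $W\to W_0$,
\item a moderate $G$-linearized divisorial sheaf $\cN_W$, and a bounded integer $b>0$,
\end{enumerate}
with the following property. If $g\in G$ acts trivially on $S$ and by the scalar $\zeta$ on $\cN$, then it acts trivially on $W$ and by $\zeta^b$ on $\cN_W$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-models}, we may assume that $S$ is canonical and $G\QQ$-factorial, and that $f\colon S\to W$ is a $G$-Mori fiber space over $W_0$. We give $W$ the structure from (P3). The class of $\cN$ is invariant, so it is $\QQ$-Cartier and $\cN+xK_S\equiv_W0$ for some $x\in\QQ$.

Let $F$ be a general fiber, of dimension $e$, and let $H=-mK_F$ be as in Theorem~\ref{thm-BAB}. The integer $b_1=-K_F\cdot H^{e-1}$ is bounded, and $b_1x=\cN|_F\cdot H^{e-1}\in\ZZ$. The Weil divisor class $b_1(\cN+xK_S)|_F$ is numerically trivial, hence torsion, of order $b_2$ say. The associated quasi-\'etale cover is a canonical Fano variety of degree $b_2(-K_F)^e$, so $b_2$ is bounded. Put $b=b_1b_2$ and
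$$\cN'=(\cN^{[b]}\otimes\omega_S^{[bx]})^{**},\qquad\cN_W=(f_*\cN')^{**}.$$
The sheaf $\cN'$ is trivial on the generic fiber. So $\cN_W$ has rank one, and its linearization is as required.

It remains to show that $\cN_W$ is moderate. The sheaf $\cN'$ is given by a vertical integral divisor that is numerically trivial over $W$. By the basepoint-free theorem, this divisor equals $f^*R$ for a $\QQ$-Cartier $\QQ$-divisor $R$, and then $\cN_W\simeq\OO_W(\lfloor R\rfloor)$. Over a component of $R-\lfloor R\rfloor$, the pullback has a multiple component, so this component appears in $B_W$. Thus it suffices to show that $R$ is moderate.

Since $\cN'$ is moderate, we can write $-aK_S\pm f^*R\sim_\QQ E^\pm+\bN^\pm_S$. For small rational $\eta>0$, the generalized pair
$$\bigl(S,\ (1-a\eta)B+\eta E^\pm,\ (1-a\eta)\bM+\eta\bN^\pm\bigr)$$
is still klt, and its log canonical class is $\pm\eta f^*R$. By (P3), $-K_W\pm\eta R$ is $\QQ$-linearly equivalent to an effective divisor plus the trace of a nef b-divisor.
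\end{proof}

\begin{theorem}\label{thm-klt}
Let $S$ be a variety of dimension $n$ with a klt log Calabi-Yau structure, and let $\cN$ be a moderate divisorial sheaf.
\begin{enumerate}
\item A finite group $G\leq\Aut(S)$ preserving the structure is $2n$-Jordan.
\item A finite group $G\leq\Aut(S,\cN)$ preserving the structure is $(2n+1)$-Jordan.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. If $S$ is not uniruled, we pass to the model of Lemma~\ref{lem-models}. There $K_S\equiv0$, so both $\cN$ and its dual are pseudo-effective. Thus $\cN\equiv0$, and Theorem~\ref{thm-CY} applies. From now on, $S$ is uniruled.

(1) We may assume that $S$ is canonical and that $S\to W$ is a $G$-Mori fiber space of relative dimension $e$. Let $K$ be the kernel of the action on $W$. With $m$ as in Theorem~\ref{thm-BAB}, let $V$ be the space of sections of $-mK_S$ on the generic fiber. It is a $\CC(W)$-vector space of bounded dimension. The group $G$ acts $\CC$-linearly on $V$, and $K$ acts faithfully and $\CC(W)$-linearly.

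By Jordan's theorem and Lemma~\ref{lem-groups}(2), $K$ has a characteristic abelian subgroup $T$ of bounded index. The characters $\chi_1,\dots,\chi_r$ of $T$ occurring in $V$ are bounded in number, separate the elements of $T$, and are permuted by $G$. Replacing $G$ by the subgroup that fixes all of them, and $K$ by its intersection with this subgroup, we may assume that $T$ is central.

Let $p\colon S\to S/T$ be the quotient, with the structure from (P2). The $\chi_i$-eigensheaf $\mathcal L_i$ of $p_*\OO_S$ is a $G$-linearized divisorial sheaf on which $T$ acts through $\chi_i$. Its $|T|$-th reflexive power is given by a divisor supported on the branch locus. Branch divisors are boundary components, so $\mathcal L_i$ is moderate.

Applying Lemma~\ref{lem-descent} to $S/T\to W$ and $\mathcal L_i$, we get data $(W_i,\cN_i,b_i)$. Consider the homomorphism
$$G\longrightarrow\prod_{i=1}^r\Aut(W_i,\cN_i).$$
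Its kernel lies in $K$, since each $W_i$ dominates $W$. The kernel meets $T$ in a group of order at most $\prod b_i$, so it has bounded order. By induction and Lemma~\ref{lem-groups}(1),(3), $G$ has an abelian subgroup of bounded index.

Finally, $K$ is $e$-Jordan by Theorem~\ref{thm-BAB}, and $G/K$ is $2(n-e)$-Jordan by induction. By Lemma~\ref{lem-groups}(4), $G$ is $2n$-Jordan.

(2) Apply Lemma~\ref{lem-descent} with $W_0$ a point. The kernel of $G\to\Aut(S)\times\Aut(W,\cN_W)$ has order at most $b$. By (1), induction, and Lemma~\ref{lem-groups}(3), $G$ has an abelian subgroup of bounded index. The kernel of $G\to\Aut(S)$ is cyclic, so Lemma~\ref{lem-groups}(4) concludes the proof.
\end{proof}

\section{Finite Covers and Coregularity}\label{sec-covers}

In this section, we reduce the general case of Theorem~\ref{thm-finite} to the klt case, by restricting to a minimal lc center. The first lemma is an equivariant form of the connectedness principle, in the spirit of~\cite[Section~3]{PS16}.

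\begin{lemma}\label{lem-invariant-place}
Let a finite group $G$ preserve a log Calabi-Yau structure $(Y,B,\bM)$ on a klt variety $Y$. Let $f\colon Y\to W$ be an equivariant contraction with $-K_Y$ ample over $W$, possibly the identity. If an invariant subvariety $V\subsetneq W$ is the image of an lc place, then there is a $G$-invariant lc place.
\end{lemma}

\begin{proof}
Only finitely many subvarieties of $W$ are images of lc places. Choose an invariant effective Cartier divisor $H$ that contains $V$, but none of those images that strictly contain $V$.

Let $\pi\colon Y'\to Y$ be an equivariant log resolution of $(Y,B+f^*H)$ on which $\bM$ descends and on which an lc place with image $V$ appears. We may assume that there is an invariant exceptional divisor $A\geq0$ with $-A$ ample over $Y$. After blowing up strata, we may also assume that distinct components of the resulting snc divisor are disjoint if they lie in one $G$-orbit. Put $h=f\circ\pi$. We shrink $W$ equivariantly around the generic point of $V$, so that the image of each of these components contains $V$.

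Let $B'$ be the crepant boundary on $Y'$, and write $K_{Y'}+B_0=\pi^*K_Y$. Fix a small $\delta>0$. For $0<\eta\ll\delta$ and $t\geq0$, put
$$\Theta=(1-\eta)B'+\eta(B_0+\delta A)+t\,h^*H.$$
Then $-(K_{Y'}+\Theta)\equiv_W(1-\eta)\bM_{Y'}-\eta(\pi^*K_Y+\delta A)$ is ample over $W$.

For $t=0$, all coefficients of $\Theta$ are less than one. Take the least $t$ for which some coefficient equals one. Then $t=O(\eta)$. So the components with coefficient one are lc places contained in $h^*H$, and their image is $V$. By lowering some coefficients slightly, we arrange that they form a single orbit $E_1,\dots,E_s$.

Now $\lceil-\Theta\rceil=P-\sum E_i$, where $P\geq0$ is $\pi$-exceptional and contains no $E_i$. By Kawamata-Viehweg vanishing, the map
$$\OO_W=h_*\OO_{Y'}(P)\longrightarrow\bigoplus_{i=1}^sh_*\OO_{E_i}(P)$$
is surjective. Each summand is nonzero at the generic point of $V$. A cyclic module over a local ring is indecomposable, so $s=1$.
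\end{proof}

\begin{lemma}\label{lem-bounded-place}
Let a finite group $G$ preserve a log Calabi-Yau structure $(Y,B,\bM)$ that is not klt. Then some lc place has a bounded $G$-orbit.
\end{lemma}

\begin{proof}
We use induction on the dimension. By Lemma~\ref{lem-models}, $Y$ is uniruled, and we may assume that it is canonical with a $G$-Mori fiber space $f\colon Y\to W$.

Suppose that no lc center dominates $W$. By (P3), the induced structure on $W$ is not klt. By induction, it has an lc center $V$ with bounded orbit, and $V$ is the image of an lc place of $Y$. We apply Lemma~\ref{lem-invariant-place} to the stabilizer of $V$.

Suppose now that some lc center dominates $W$. Let $F$ be a general fiber, of dimension $e$, and let $H=-mK_F$ be as in Theorem~\ref{thm-BAB}. Let $\pi\colon F'\to F$ be a log resolution of the restricted structure on which the nef part descends, with crepant boundary $B'$. The ideal $\mathcal J=\pi_*\OO_{F'}(\lceil-B'\rceil)$ cuts out the non-klt locus on $F$.

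Kawamata-Viehweg vanishing gives $H^i(F,\mathcal J(jH))=0$ for $i,j>0$. So $\mathcal J((e+1)H)$ is globally generated, by Castelnuovo-Mumford regularity. By B\'ezout's theorem, the non-klt locus on $F$ has at most $(e+1)^eH^e$ components. Hence the non-klt locus of $Y$ has boundedly many horizontal components. We apply Lemma~\ref{lem-invariant-place} to the stabilizer of one of them and the identity of $Y$.
\end{proof}

\begin{definition}
Let $(X,B,\bM)$ be a dlt log Calabi-Yau structure as in (P1). A finite Galois cover $p\colon Y\to X$, with $Y$ normal and connected, is \emph{admissible} if the crepant pullback of the structure has effective boundary.
\end{definition}

Let $G$ be the Galois group of an admissible cover, $S\subset X$ an lc center of codimension $r$, and $V$ a component of $p^{-1}(S)$. We write $G_V$ for the stabilizer of $V$ and $I_V$ for its pointwise stabilizer. Near a general point of $S$, the variety $X$ is a polydisc and $B=\{z_1\cdots z_r=0\}$. We call the fundamental group $\ZZ^r$ of the complement of $B$ in this polydisc the \emph{local group} of $S$.

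\begin{lemma}\label{lem-inertia}
Up to conjugation, $I_V$ is the image of the local group of $S$. It is central in $G_V$, and $G_V$ preserves every component of $p^{-1}(\lfloor B\rfloor)$ through $V$. Moreover, $V^\nu\to S$ is an admissible cover with group $G_V/I_V$.
\end{lemma}

\begin{proof}
By admissibility and purity of the branch locus, $p$ is \'etale over the complement of $B$ in the polydisc. So near a general point of $V$, the cover is a quotient of a Kummer cover $z_i=w_i^m$, $1\leq i\leq r$. This gives the first claim. It also shows that exactly one prime divisor $E_i$ through $V$ lies over $\{z_i=0\}$, that $E_i$ is normal at the generic point of $V$, and that the groups $I_{E_i}$ generate $I_V$. In particular, $G_V$ preserves each $E_i$.

The group $I_{E_i}$ acts on the normal line at the generic point of $E_i$ through a faithful character. Conjugation by $G_V$ does not change this character. Hence $I_{E_i}$ is central in $G_V$.

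Adjunction commutes with finite pullback, and adjunction for an effective boundary gives an effective boundary. So $E_1^\nu\to p(E_1)$ is admissible. The last claim follows by induction on $r$.
\end{proof}

\begin{theorem}\label{thm-covers}
Let $(X,B,\bM)$ be a dlt log Calabi-Yau structure of coregularity $c$, and let $p\colon Y\to X$ be an admissible cover with group $G$. Then there are a minimal lc center $S$, a component $V$ of $p^{-1}(S)$, and a subgroup $I_V\leq N\leq G_V$ of bounded index in $G$, such that $N/I_V$ is abelian with at most $2c$ generators.
\end{theorem}

\begin{proof}
We first find $S$ and $V$ with $[G:G_V]$ bounded, by induction on the dimension. If the structure is klt, we take $V=Y$. Otherwise, Lemma~\ref{lem-bounded-place} gives an lc place over $Y$ with bounded orbit. Its center is a component of the preimage of an lc center of $X$. By Lemma~\ref{lem-inertia}, a component $E$ of $p^{-1}(\lfloor B\rfloor)$ through this center has bounded orbit as well. We apply the induction hypothesis to the admissible cover $E^\nu\to p(E)$ and take the image in $Y$.

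The group $G_V/I_V$ acts faithfully on $V^\nu$, which has dimension $c$. It preserves the pullback of the klt structure on $S$. We conclude by Theorem~\ref{thm-klt}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-finite}]
Let $G$ act on $Y$. Let $X$ be a $\QQ$-factorial dlt modification of $Y/G$. Its normalization in $\CC(Y)$ is an admissible cover. Take $N$ as in Theorem~\ref{thm-covers}. By Lemma~\ref{lem-inertia}, $I_V$ is central in $N$ and generated by at most $n-c$ elements. Every subgroup of $N$ is again a central extension of the required form, so we may replace $N$ by its normal core.
\end{proof}

\section{Fundamental Groups and Coregularity}

In this section, we pass from finite quotients to the fundamental group and prove Theorem~\ref{thm-main}. The next statement ensures that finite quotients lose no information. Its proof follows the reduction along Mori fiber spaces used in~\cite{BF24,BF26}; compare also~\cite[Theorem~4.2]{JL26}.

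\begin{proposition}\label{prop-polycyclic}
If $(X,D)$ has a log Calabi-Yau structure $(X,B,\bM)$, then $\preg(X,D)$ is virtually polycyclic.
\end{proposition}

\begin{proof}
Virtually polycyclic groups are closed under quotients and extensions. They include all finitely generated virtually nilpotent groups. We use induction on the dimension, and we assume $D=D_{\rm st}$.

Pass to a $\QQ$-factorial dlt modification, and add the exceptional divisors to $D$ with coefficient one. The new group surjects onto the old one. If $K_X$ is pseudo-effective, then $B=0$ and $K_X\equiv0$, so Theorem~\ref{thm-inputs}(3) applies. Otherwise we run a $K_X$-MMP, and we may assume that $f\colon X\to W$ is a Mori fiber space.

The class $-(K_X+D)\sim_\QQ B-D+\bM_X$ is pseudo-effective. It is thus nef over $W$, as the relative Picard number is one. By Theorem~\ref{thm-inputs}(3), $\preg(F,D|_F)$ is virtually nilpotent for a general fiber $F$.

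Put $\Gamma=\preg(X,D)$. Over a dense open set $U\subset W_{\rm reg}$, the space $X_{\rm reg}\setminus\Supp D$ is a topological fiber bundle. So the image $\Gamma_F$ of $\preg(F,D|_F)$ is normal in $\Gamma$, and $\Gamma/\Gamma_F$ is a quotient of $\pi_1(U)$.

For each prime divisor $P\subset W\setminus U$, choose a prime divisor $E\subset X$ dominating $P$. Let $l_P$ be its multiplicity in $f^*P$, and let $1-1/m_P$ be its coefficient in $D$. A loop around $E$ maps to the $l_P$-th power of a loop around $P$. Hence $\Gamma/\Gamma_F$ is a quotient of $\preg(W,D_W)$, where
$$D_W=\sum_P\Bigl(1-\frac1{l_Pm_P}\Bigr)P.$$
The lc threshold of $f^*P$ is at most $1/(l_Pm_P)$, so $D_W\leq B_W$ in (P3). By induction, $\Gamma/\Gamma_F$ is virtually polycyclic, and therefore so is $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Put $\Gamma=\preg(X,D)$, and let $(X',B',\bM)$ be a $\QQ$-factorial dlt modification of the given structure. Then $\Gamma$ is a quotient of $\pi_1(X'_{\rm reg}\setminus\Supp B')$. For each of the finitely many minimal lc centers $S\subset X'$, fix a connecting path, and let $T_S\leq\Gamma$ be the image of the local group $\ZZ^{n-c}$.

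Let $\Gamma_j$ be the intersection of all subgroups of index at most $j$. It has finite index, and it defines a Galois cover of $X'$ with group $\Gamma/\Gamma_j$. This cover is admissible. Indeed, exceptional divisors have coefficient one in $B'$. Along a divisor with coefficient $1-1/m<1$ in $D_{\rm st}$, the ramification index divides $m$, and $D_{\rm st}\leq B$.

We apply Theorem~\ref{thm-covers} and Lemma~\ref{lem-inertia}. After conjugating, we get a minimal lc center $S$ and a subgroup $N\geq T_S\Gamma_j$ of bounded index in $\Gamma$ such that
$$[N,T_S]\leq\Gamma_j,\qquad N/T_S\Gamma_j\text{ is abelian with at most $2c$ generators.}$$
The bound on the index is independent of $j$, and $\Gamma$ is finitely generated. So one pair $(S,N)$ works for infinitely many $j$. Put $T=T_S$.

By Proposition~\ref{prop-polycyclic} and Mal'cev's theorem~\cite[Chapter~1]{Seg83}, every subgroup of $\Gamma$ is closed in the profinite topology. Thus $\bigcap_j\Gamma_j=1$ and $\bigcap_jT\Gamma_j=T$. It follows that $T$ is central in $N$ and that $Q=N/T$ is abelian. Every finite quotient of $Q$ is a quotient of some $N/T\Gamma_j$, so it has at most $2c$ generators. Since $Q$ is a finitely generated abelian group, the same holds for $Q$.

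The loops generating $T$ can be chosen in an arbitrarily small neighborhood of one point of $X$. If $(X,D)$ is klt, then $T$ is therefore finite by Theorem~\ref{thm-inputs}(1). Finally, we replace $N$ by its normal core and $T$ by its intersection with this core.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor-nilp} and~\ref{cor-nef}]
A central extension of an abelian group has class at most two. Moreover, $Q$ is trivial for $c=0$, and $T$ is trivial for $c=n$. This gives Corollary~\ref{cor-nilp}. For Corollary~\ref{cor-nef}, take $B=D$ and let $\bM$ be the b-divisor defined by $-(K_X+D)$. If $(X,D)$ is klt, this structure has coregularity $n$.
\end{proof}

\section{Sharpness of the Bounds}\label{sec-sharp}

In this section, we check that the shape of Theorem~\ref{thm-main} cannot be improved. The first example extends the surface examples of~\cite{GLM23} to all dimensions.

\begin{example}
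Let $0\leq c\leq n$, and let $L_1,\dots,L_{n-c}$ be line bundles on an abelian variety $A$ of dimension $c$. Let $X$ be the fiber product over $A$ of the bundles $\PP(\OO_A\oplus L_i)$, and let $B$ be the sum of the divisors at zero and at infinity. Then $(X,B)$ is log Calabi-Yau of coregularity $c$. Its group is the central extension of $\ZZ^{2c}$ by $\ZZ^{n-c}$ with commutator form $(c_1(L_i))_i$.

For a prime $p$, the pair $(X,D)$ with $D=(1-1/p)B$ is klt, and $\preg(X,D)$ is the quotient of this extension by $p\ZZ^{n-c}$. This group is virtually $\ZZ^{2c}$, so the absolute coregularity of $(X,D)$ is exactly $c$ by Theorem~\ref{thm-main}.

If all $L_i$ are trivial, then $\preg(X,D)=\ZZ^{2c}\times(\ZZ/p)^{n-c}$. Every subgroup of index less than $p$ needs $n+c$ generators. Hence neither of the numbers $n-c$ and $2c$ in Theorem~\ref{thm-main} can be lowered.

If $0<c<n$ and $L_1$ is a principal polarization, then every subgroup of index less than $p$ surjects onto $(\ZZ/p)^{2c}$ and is therefore not abelian. Hence class two is needed.
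\end{example}

\begin{example}
For $m\geq5$, consider $\PP^1$ with $D=(1-\frac1m)(\{0\}+\{\infty\})+\frac2m\{1\}$. This is a klt Calabi-Yau pair with $c=n=1$ and group $\ZZ/m$. So one cannot require $Q$ to be torsion-free.
\end{example}

\begin{example}
Let $D$ be the orbifold branch divisor of $(\PP^1)^n\to(\PP^1)^n/S_n=\PP^n$. The toric boundary descends to a log Calabi-Yau structure of coregularity zero on $(\PP^n,D)$, and $\preg(\PP^n,D)=S_n$. So the index cannot be bounded in terms of the coregularity alone.
\end{example}

\end{document}
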